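\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[On scattering for the massless Maxwell--Dirac system]{On scattering for the massless Maxwell--Dirac system\\ with large spherically symmetric data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $L^2$-critical massless Dirac--Coulomb system
$$
i\pt_t\Psi=-i\alpha\cdot\nabla\Psi+g\,(|x|^{-1}\ast|\Psi|^2)\Psi
$$
on $\R^3$, to which the massless Maxwell--Dirac system reduces in spherical symmetry. Our first result is a scale-invariant space-time bound for all spherically symmetric $H^1$ solutions, with a constant that depends on the solution only through its charge and its symmetry type.

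Our second result is that every such solution scatters in $L^2$ to a free wave, once a logarithmic phase depending only on time has been removed. No smallness or decay of the data is assumed, and $g$ may have either sign. The proofs combine finite speed of propagation and Newton's theorem with a rigidity result for solutions that neither absorb nor emit radiation.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The subject of this paper is the long-time behavior of large solutions to the massless Dirac--Coulomb system
\begin{equation}\label{eq:DC}
\left\{\begin{array}{l}
i\pt_t\Psi_j=-i\alpha\cdot\nabla\Psi_j+V\Psi_j,\qquad j=1,\dots,N,\\[1ex]
V=g\,|x|^{-1}\ast|\Psi|^2,\qquad |\Psi|^2=\sum_j|\Psi_j|^2 .
\end{array}\right.
\end{equation}
The unknowns are spinors $\Psi_j:\R\times\R^3\to\C^4$. The $\alpha_k$ are the Dirac matrices in the standard representation, and $g\in\R$ is a coupling constant. This is the form taken by the Maxwell--Dirac equations when the magnetic field vanishes \cite{CG}.

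We begin with the basic facts. By Hardy's inequality, the nonlinearity is locally Lipschitz on $H^1(\R^3)$. Hence an $H^1$ datum gives a unique maximal solution, which can be continued as long as its $H^1$ norm stays bounded. The charge
$$
Z=\int_{\R^3}|\Psi(t,x)|^2\,dx
$$
is conserved. It is also invariant under the scaling symmetry $\Psi\mapsto\lambda^{3/2}\Psi(\lambda t,\lambda x)$, so the problem is $L^2$-critical. The conserved energy has no sign and controls no norm.

We call $\Psi$ \emph{spherically symmetric} if rotations act on it by unitary mixing of its components. That is, for some representation $\pi:SU(2)\to U(N)$,
\begin{equation}\label{eq:sym}
\mathrm{diag}(U,U)\,\Psi_j(R_U^{-1}x)=\sum_l\pi(U)_{lj}\Psi_l(x)\qquad\text{for all }U\in SU(2),
\end{equation}
where $R_U$ is the rotation associated with $U$. By uniqueness, the flow preserves \eqref{eq:sym}. This class contains the singlet ansatz of \cite{FSY} and any finite number of closed shells. It also covers a single spinor in a partial wave subspace of angular momentum $1/2$, because such a spinor has the same density as the normalized doublet that it generates.

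Under \eqref{eq:sym}, the density and the current $\mathbf J=\sum_j\Psi_j^*\alpha\Psi_j$ are radial. With $\mathbf E=-\nabla V$, the field $\pt_t\mathbf E+4\pi g\mathbf J$ is radial and divergence free, so it vanishes. Thus, for $g>0$, the triple $(\Psi,\mathbf E,\mathbf B=0)$ solves the full Maxwell--Dirac system. Conversely, a regular spherically symmetric solution of that system has $\mathbf B=0$ and reduces to \eqref{eq:DC} in the Coulomb gauge.

For the three-dimensional Maxwell--Dirac system, local well-posedness holds almost down to the charge class \cite{DFS}. The description of the long-time dynamics, however, is perturbative. Small solutions of the massive system were studied in \cite{Ge,FST,HIS}, and modified scattering for the massive version of \eqref{eq:DC} with small weighted data was proved in \cite{CKLY}. In the massless case there are small data results in \cite{GM} and, for dimensions $d\geq4$, in \cite{GO}.

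The large data scattering results that we know of concern other nonlinearities and carry an extra hypothesis. Examples are an a priori bound on a dispersive norm \cite{CHL}, closeness to the Majorana condition \cite{CH}, or closeness to the nonrelativistic limit \cite{CHN}. To our knowledge, it has been open whether large solutions of the massless system scatter, even in spherical symmetry. We settle the spherically symmetric case.

\subsection{Long-time dynamics for data of arbitrary size}
We write
$$
\rho(t,r)=\int_{|x|=r}|\Psi(t,x)|^2\,dS,\qquad Q(t,r)=\int_{|x|\leq r}|\Psi(t,x)|^2\,dx .
$$
The first result says that charge can stay near the origin only at times and scales at which radiation is absorbed or emitted.

\begin{thm}[\bf Space-Time Bound]\label{thm:bound}
Let $\Psi(0)\in H^1(\R^3)$ satisfy \eqref{eq:sym}. Then the solution of \eqref{eq:DC} is global and has the following properties, where $C$ depends only on $g$, $\pi$ and an upper bound for $Z$.
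\begin{enumerate}
\item[$(i)$] {\bf Radiation densities:} The limits $h_\pm(y)^2=\lim_{t\to\pm\infty}\rho(t,|t-y|)$ exist for every $y\in\R$, and $\int h_\pm^2\leq Z$.
\item[$(ii)$] {\bf Control of the charge by the radiation:} For all $t\in\R$ and $r>0$,
$$
Q(t,r)\leq C\int_\R\frac{h_+(y)^2+h_-(y)^2}{(1+|t-y|/r)^{3/4}}\,dy .
$$
\item[$(iii)$] {\bf Integrated decay:} For all $R>0$,
$$
\frac1R\int_\R Q(t,R)^2\,dt+\int_\R\int_{R\leq|x|\leq2R}|\nabla V|^2\,dx\,dt\leq C .
$$
\end{enumerate}
\end{thm}

Global existence is needed to formulate the statement, and we prove it in Appendix~\ref{app:global} to keep the paper self-contained. The point of the theorem is the estimate, which is uniform over all times, all scales and all data of bounded charge. It leads to our second result.

\begin{thm}[\bf Scattering]\label{thm:scat}
Let $\Psi$ be as in Theorem~\ref{thm:bound}, and set $\Theta(t)=\int_0^tV(s,|s|)\,ds$, where $V$ is regarded as a function of $(t,|x|)$.
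\begin{enumerate}
\item[$(i)$] {\bf All the charge is radiated:} We have $\int h_\pm^2=Z$ and
$$
\lim_{A\to\infty}\ \limsup_{t\to\pm\infty}\int_{||x|-|t||\geq A}|\Psi(t,x)|^2\,dx=0 .
$$
\item[$(ii)$] {\bf Asymptotic freedom:} There are unique $\Psi_\pm\in L^2(\R^3)$ such that
$$
\big\|e^{i\Theta(t)}\Psi(t)-e^{-t\alpha\cdot\nabla}\Psi_\pm\big\|_{L^2}\to0\quad\text{as }t\to\pm\infty .
$$
\item[$(iii)$] {\bf The phase:} $\Theta(t)=\pm gZ\log|t|+o(\log|t|)$ as $t\to\pm\infty$.
\end{enumerate}
\end{thm}

\noindent
Several remarks are in order.

\subsubsection*{The Gauge}
By $(iii)$, the phase cannot be omitted when $gZ\neq0$. Since it does not depend on $x$, it is a gauge transformation. In the gauge with scalar potential $V(t,r)-V(t,|t|)$, the spinor scatters with no correction.

\subsubsection*{Comparison with Boson Stars}
If $-i\alpha\cdot\nabla$ is replaced by $\sqrt{-\Delta}$ and $g<0$, both theorems fail for large charge. That equation has radial standing waves and radial solutions that collapse in finite time \cite{FL,LL}. For \eqref{eq:DC} there is no critical charge.

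\subsubsection*{What Remains Open}
We do not treat data without symmetry. We also do not treat the massive system, for which stationary solutions \cite{EGS} have to be taken into account. Convergence in Theorem~\ref{thm:scat} is obtained in the critical space $L^2$ only. The constant in Theorem~\ref{thm:bound} comes from a compactness argument and is not explicit.

\bigskip
We now describe the method. Its starting point is the idea of Lenzmann and Lewin \cite{LL} for the boson star equation. A commutator bound limits the speed at which mass can move, and Newton's theorem makes the potential harmless away from the origin, so that the origin is the only place where a radial solution can concentrate. For the Dirac operator the commutator with a cutoff is a bounded matrix, and the speed limit becomes an exact monotonicity of $Q$ along light rays. We use the two facts on rays that run out to infinity. They show that, apart from a free part of size $h_\pm$, the solution is bounded by $(Z-Q)^{1/2}r^{-1/2}$ in the radial variables, however large the potential is.

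If Theorem~\ref{thm:bound} failed, we would obtain a nonzero solution with $h_\pm=0$. We show that such a solution leads to a static one, and that a static one is not square integrable at the origin.

The passage to a nearly minimal counterexample follows Kenig and Merle \cite{KM}. The classification of non-radiating solutions is modeled on the work of Duyckaerts, Kenig and Merle on wave equations \cite{DKM,CDKM}. We also use flux estimates on light cones as in \cite{CT}, the doubling argument of \cite{PQS}, and the proof of linear estimates by rescaling as in \cite{Si}.

\bigskip
\noindent\textbf{Conventions.}
Constants implicit in $\lesssim$ may depend on $g$, $\pi$ and an upper bound for the charge. We set $\Pi=\R\times(0,\infty)$. For $P=(t,r)$ and $P'=(t',r')$, we write $P\preceq P'$ if $r'\geq r+|t'-t|$. The two \emph{outward rays} from $P$ are $P^\pm_\sigma=(t\pm\sigma,r+\sigma)$, $\sigma\geq0$.

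\section{Proof of Theorem \ref{thm:bound}}

\subsection*{Step 1 (Reduction and Finite Speed of Propagation)}
Recall from \cite[Section 4.6]{Th} that $L^2(\R^3;\C^4)$ is an orthogonal sum of partial wave subspaces. Each is isometric to $L^2(0,\infty)^2$ and carries an integer $\kappa\neq0$. On it, $-i\alpha\cdot\nabla$ acts by
$$
(f^+,f^-)\mapsto\big((-\pt_r+\kappa/r)f^-,\ (\pt_r+\kappa/r)f^+\big).
$$
By \eqref{eq:sym}, the $\Psi_j$ only have components whose angular momentum $|\kappa|-1/2$ occurs in $\pi$. We label these finitely many components by an index $a$ and put
$$
u_a=\frac{f_a^+-if_a^-}{\sqrt2},\qquad v_a=\frac{f_a^++if_a^-}{\sqrt2},\qquad\psi_a=(u_a,v_a),\qquad k=\max_a|\kappa_a| .
$$
We write $u$, $v$, $\psi$ for the vectors of all components, so that $\rho=|\psi|^2=|u|^2+|v|^2$. The equation becomes
\begin{equation}\label{eq:uv}
(\pt_t+\pt_r+iV)u_a=-\frac{\kappa_a}{r}v_a,\qquad(\pt_t-\pt_r+iV)v_a=\frac{\kappa_a}{r}u_a .
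\end{equation}
By Hardy's inequality, $\psi$ is continuous in time with values in $H^1_0(0,\infty)$. From $\pt_t\rho+\pt_r(|u|^2-|v|^2)=0$ and Newton's theorem we get
\begin{equation}\label{eq:Q}
(\pt_r+\pt_t)Q=2|v|^2,\qquad(\pt_r-\pt_t)Q=2|u|^2,\qquad V=g\int_r^\infty\frac{Q(t,s)}{s^2}\,ds .
\end{equation}

From now on, a \emph{solution} is a pair $(\psi,Q)$ satisfying \eqref{eq:uv}--\eqref{eq:Q} in distributions on $r>0$, with $\psi$ continuous and $Q\geq0$ bounded. We allow a point charge $Q(t,0^+)>0$, which may appear in limits. Solutions are mapped to solutions by \emph{rescaling at $(t_0,\lambda)$}, that is, by
$$
(\psi,Q)\mapsto(\lambda^{1/2}\psi,Q)(t_0+\lambda t,\lambda r).
$$
By \eqref{eq:Q}, we have $\pt_rQ=|\psi|^2$ and
\begin{equation}\label{eq:flux}
\frac{d}{d\sigma}Q(P^+_\sigma)=2|v(P_\sigma^+)|^2,\qquad\frac{d}{d\sigma}Q(P^-_\sigma)=2|u(P_\sigma^-)|^2 .
\end{equation}
Hence $Q(P)\leq Q(P')$ whenever $P\preceq P'$. In particular, the charge $Z=\sup Q$ equals $\lim_{r\to\infty}Q(t,r)$ for every $t$.

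For a real potential $V$, let $\vartheta^\pm(\sigma)=\int_0^\sigma V(P^\pm_{\sigma'})\,d\sigma'$. On a component with parameter $\kappa$, define
$$
\cT_V(u,v)(P)=\kappa\int_0^\infty\Big(e^{i\vartheta^+(\sigma)}v(P^+_\sigma),\ e^{-i\vartheta^-(\sigma)}u(P^-_\sigma)\Big)\frac{d\sigma}{r+\sigma}.
$$

\begin{lemma}\label{lem:rad}
Let $(\psi,Q)$ be a solution on $\Pi$. Then $\psi=\psi^\sharp+\psi^\flat$, where $\psi^\flat=\cT_V\psi$ is continuous and
\begin{equation}\label{eq:flat}
|\psi^\flat(t,r)|^2\leq k^2\,\frac{Z-Q(t,r)}{r},\qquad|u^\sharp(t,r)|=h_+(t-r),\qquad|v^\sharp(t,r)|=h_-(t+r).
\end{equation}
Here $h_+$ and $h_-$ are the limits of $|u|$ along $P_\sigma^+$ and of $|v|$ along $P^-_\sigma$, and $\int h_\pm^2\leq Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:uv},
$$
\frac{d}{d\sigma}\big(e^{i\vartheta^+}u_a(P_\sigma^+)\big)=-\kappa_ae^{i\vartheta^+}\frac{v_a(P_\sigma^+)}{r+\sigma}.
$$
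By the Cauchy--Schwarz inequality and \eqref{eq:flux},
$$
\int_0^\infty\frac{|v(P^+_\sigma)|}{r+\sigma}\,d\sigma\leq\Big(\frac{Z-Q(P)}{2r}\Big)^{1/2},
$$
and the part $\sigma\geq S$ of the integral is $O(S^{-1/2})$. Thus $u^\sharp(P)=\lim_\sigma e^{i\vartheta^+}u(P^+_\sigma)$ exists and $u^\flat$ is continuous. The same argument applies to $v$. The bound on $\int h_\pm^2$ is Fatou's lemma.
\end{proof}

We put $H=(h_+^2+h_-^2)^{1/2}$ and
$$
\cH(t,r)=\int_\R\frac{H(y)^2\,dy}{(1+|t-y|/r)^{3/4}} .
$$
A solution on $\Pi$ is \emph{non-radiating} if $H=0$. Equivalently, $\psi=\cT_V\psi$, or $r|\psi|^2$ is bounded.

Let $0<s_1\leq s_2$. A function $W>0$ on $\Pi$ is a \emph{weight of type $(s_1,s_2)$} if $r^{s_1}W$ is non-increasing for the order $\preceq$ and $r^{s_2}W$ is non-decreasing in $r$. Sums of such weights have the same type. We write $\|\phi\|_W=\sup|\phi|/W$. Since $W(P_\sigma^\pm)\leq(1+\sigma/r)^{-s_1}W(P)$, the operator $\cT_V$ is bounded in this norm. Moreover,
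\begin{equation}\label{eq:pert}
\|(\cT_V-\cT_{V'})\phi\|_W\leq C_{s_1}k\,\eps\,\|\phi\|_W\qquad\text{if }|V-V'|\leq\eps/r,
\end{equation}
because the phases differ by at most $\eps\log(1+\sigma/r)$. The value of $\cT_V\phi$ at $P$ involves only points $P'\succeq P$, so these facts also hold on each set $\{r\geq r_0\}$. The lower bounds for $1-\cT_{\zeta/r}$ that we need are proved in Appendix~\ref{app:linear}.

\subsection*{Step 2 (Regions of Small Charge)}
For a constant $\eps_0>0$ and a solution on $\Pi$, define
$$
\ell(t)=\sup\{r>0:Q(t,r)\leq\eps_0\},\qquad\sup\emptyset=0 .
$$
If $Z\leq\eps_0$, then $\ell\equiv\infty$. Otherwise $\ell$ is finite, and it is $1$-Lipschitz by the monotonicity of $Q$. In that case $Q(t,\ell(t))=\eps_0$ whenever $\ell(t)>0$.

\begin{lemma}\label{lem:small}
There is $\eps_0>0$, depending only on $g$ and the $\kappa_a$, such that every solution on $\Pi$ satisfies
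\begin{equation}\label{eq:small}
Q(t,r)-Q(t,0^+)\lesssim\Big(\frac r{\ell(t)}\Big)^{3/4}+\cH(t,r).
\end{equation}
\end{lemma}

\begin{proof}
Set
$$
W_0=r^{-1/12}(r+\ell(t))^{-5/12},\qquad W_H=\Big(r^{-1/8}\int_\R\frac{H(y)^{3/2}\,dy}{(r+|t-y|)^{7/8}}\Big)^{2/3}.
$$
Both $r+\ell(t)$ and $r+|t-y|$ are non-decreasing for $\preceq$. Hence $W=W_0+W_H+\delta r^{-1/2}$ is a weight of type $(1/12,2/3)$ for each $\delta>0$. By \eqref{eq:flat}, $A=\|\psi^\flat\|_W$ is finite. We estimate the two terms on the right of
$$
\psi^\flat-\cT_0\psi^\flat=\cT_V\psi^\sharp+(\cT_V-\cT_0)\psi^\flat .
$$

By \eqref{eq:flat} and H\"older's inequality,
$$
|\cT_V\psi^\sharp(t,r)|\lesssim\int_\R\frac{H(y)\,dy}{r+|t-y|}\lesssim W_H(t,r).
$$
Next, \eqref{eq:Q} gives $|V|\leq|g|\eps_0/r+2|g|Z/(r+\ell(t))$. With $D=r+\ell(t)$, it follows that
$$
|e^{\pm i\vartheta^\pm(\sigma)}-1|\leq|g|\eps_0\log(1+\sigma/r)+\min\big(2,\,2|g|Z\sigma/D\big).
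$$
For the first term we use $|\psi^\flat|\leq AW$, and for the second $|\psi^\flat|\lesssim r^{-1/2}$. Since
$$
\int_0^\infty\min(1,\sigma/D)\,(r+\sigma)^{-3/2}\,d\sigma\lesssim D^{-1/2}\leq W_0,
$$
we obtain $\|\psi^\flat-\cT_0\psi^\flat\|_W\leq C_1\eps_0A+C_2$. Here $C_1$ does not depend on $Z$, and neither constant depends on $\delta$.

Now apply Lemma~\ref{lem:linear}(a) with $\zeta=0$, for which $\gamma=|\kappa_a|>2/3$. If $\eps_0$ is small, it gives $A\lesssim1$. Letting $\delta\to0$, we find $|\psi^\flat|\lesssim W_0+W_H$.

It remains to integrate $|\psi(t,r')|^2$ over $0<r'<r$. The contribution of $\psi^\sharp$ is at most $\int_{t-r}^{t+r}H^2\lesssim\cH(t,r)$. We may assume $r\leq\ell(t)$, since otherwise \eqref{eq:small} follows from $Q\leq Z$. Then $W_0$ contributes $O((r/\ell(t))^{5/6})$.

For $W_H$, split $H$ into its parts on $|y-t|\leq r$ and on $|y-t|>r$. The kernel $r'^{-1/8}(r'+s)^{-7/8}$ is homogeneous of degree $-1$, and $\int_0^\infty(1+s)^{-7/8}s^{-3/4}ds<\infty$. By Schur's test it is bounded on $L^{4/3}(0,\infty)$. So the first part contributes $O(\int_{t-r}^{t+r}H^2)$. By H\"older's inequality, the second part contributes at most a constant times
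$$
r^{5/6}\Big(\int_{|s|>r}\frac{H(t+s)^2}{|s|^{3/4}}\,ds\Big)\Big(\int_{|s|>r}|s|^{-5/4}ds\Big)^{1/3}\lesssim\cH(t,r).\qedhere
$$
\end{proof}

We fix this $\eps_0$. Let $\cC$ be the set of non-radiating solutions with $Z>0$ and $Q(t,0^+)=0$ for all $t\leq0$. By \eqref{eq:small}, every element of $\cC$ has $Z>\eps_0$. The next lemma produces elements of $\cC$.

\begin{lemma}\label{lem:extract}
Let $(\psi_n,Q_n)$ be solutions on $\Pi$ with bounded charges. Suppose that
$$
Q_n(t,0^+)=0\ \text{ for }t\leq0,\qquad\ell_n(0)=1,\qquad\int_{-n}^nH_n^2\to0 .
$$
Then $\cC$ contains an element of charge at most $\limsup_nQ_n(0,n)$.
\end{lemma}

\begin{proof}
Start from $t^0=0$. If $\ell_n(t)<\ell_n(t^j)/2$ for some $t\in[t^j-n\ell_n(t^j)/4,\,t^j]$, call this point $t^{j+1}$. All these intervals lie in $[-n/2,0]$, where $\ell_n$ is continuous and positive. So the process stops at some $t_n$, and $\lambda_n=\ell_n(t_n)\leq1$.

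Rescale at $(t_n,\lambda_n)$ and mark the new quantities with a tilde. Then
$$
\tilde\ell_n\geq\tfrac12\ \text{ on }[-n/4,0],\qquad\tilde Q_n(0,1)=\eps_0,\qquad\int_{-n/2}^{n/2}\tilde H_n^2\to0 .
$$
By monotonicity, $\tilde Q_n(0,n/2)\leq Q_n(0,n)$. By \eqref{eq:flat} and Lemma~\ref{lem:compact}, a subsequence of $\tilde Q_n$ converges locally uniformly to the function $Q$ of a non-radiating solution. Its charge lies between $\eps_0$ and $\limsup Q_n(0,n)$. Finally, $\tilde\cH_n\to0$ pointwise, so \eqref{eq:small} gives $Q(t,r)\lesssim r^{3/4}$ for $t\leq0$.
\end{proof}

\subsection*{Step 3 (Solutions with Nearly Constant Exterior Charge)}

\begin{lemma}\label{lem:static}
For each $Z_0\geq0$ there is $\eps\in(0,1)$ such that every non-radiating solution with $|Q-Z_0|\leq\eps$ on $\{r\geq1\}$ has $\psi\equiv0$.
\end{lemma}

\begin{proof}
Put $\zeta=gZ_0$ and
$$
\gamma_a=\mathrm{Re}\sqrt{\kappa_a^2-\zeta^2},\qquad s_a=\max(1/2,\ \gamma_a-1/2).
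$$
Note that $s_a+1>\gamma_a$. By \eqref{eq:Q} and \eqref{eq:flat}, we have $|\psi|\lesssim r^{-1/2}$ and $r|V|+r^2|\nabla V|\lesssim1$ on $\Pi$. On $\{r\geq1\}$, we also have
\begin{equation}\label{eq:ext}
|\psi|\lesssim\eps^{1/2}r^{-1/2},\qquad|V-\zeta/r|\lesssim\eps/r .
\end{equation}

\smallskip
\emph{Decay.} We claim that $|\psi_a|\lesssim r^{-s_a}$ on $\Pi$. We may assume $s_a>1/2$, in which case $s_a<\gamma_a$. The weight $W=r^{-s_a}+\delta r^{-1/2}$ has type $(1/2,s_a)$, and $\|\psi_a\|_W<\infty$. On $\{r\geq1\}$, \eqref{eq:pert} gives
$$
|\psi_a-\cT_{\zeta/r}\psi_a|\lesssim\eps\|\psi_a\|_WW .
$$
On $\{r\leq1\}$, the left side is $\lesssim r^{-1/2}\leq W$. For small $\eps$, Lemma~\ref{lem:linear}(a) yields $\|\psi_a\|_W\lesssim1$, and we let $\delta\to0$. Lemma~\ref{lem:gain} then gives $|\nabla\psi_a|\lesssim r^{-s_a-1}$.

\smallskip
\emph{Independence of time.} For $b\in\R$, let a superscript $b$ denote translation in time by $b$. Put $\phi=\psi^b-\psi$. By what we just proved,
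$$
A=\max_a\ \sup_{r\geq1}\ r^{s_a+1}|\phi_a|
$$
is finite. We have
\begin{equation}\label{eq:diff}
\phi=\cT_V\phi+(\cT_{V^b}-\cT_V)\psi^b,\qquad Q^b-Q=-\int_r^\infty\big(|\psi^b|^2-|\psi|^2\big)\,dr' .
\end{equation}
On $\{r\geq1\}$, it follows from \eqref{eq:ext} and $s_a\geq1/2$ that
$$
|Q^b-Q|\lesssim\eps^{1/2}Ar^{-1},\qquad|V^b-V|\lesssim\eps^{1/2}Ar^{-2}.
$$
The phases in $\cT_{V^b}$ and $\cT_V$ therefore differ by $O(\eps^{1/2}A/r)$. With the decay of $\psi_a$ and \eqref{eq:pert}, this gives
$$
|\phi_a-\cT_{\zeta/r}\phi_a|\lesssim\eps^{1/2}A\,r^{-s_a-1}\qquad\text{for }r\geq1 .
$$
By Lemma~\ref{lem:linear}(b), $A\lesssim\eps^{1/2}A$. Hence $A=0$ if $\eps$ is small.

Now let $Y(r)=\sup\{|\phi(t,r')|:t\in\R,\ r'\geq r\}$, which vanishes for $r\geq1$. Fix $r_1\in(0,1)$ and let $r_1\leq r\leq1$. By \eqref{eq:diff}, both $|Q^b-Q|$ and $|V^b-V|$ are at most $C(r_1)\int_r^1Y$, and they vanish for $r\geq1$. Consequently $Y(r)\leq C(r_1)\int_r^1Y$. Gronwall's lemma gives $\phi\equiv0$. Thus $\psi$ and $Q$ do not depend on $t$.

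\smallskip
\emph{The static case.} Fix $a$, drop it from the notation, and put $\gamma=\mathrm{Re}\sqrt{\kappa^2-g^2Z^2}$.

Suppose first that $\gamma<1/2$. Since $rV\to gZ$ as $r\to\infty$, we can combine \eqref{eq:pert} with Lemma~\ref{lem:linear}(b) for $s=1/2$ on $\{r\geq r_0\}$, with $r_0$ large. This shows that $(u,v)$ vanishes there. It solves a linear ODE, so it vanishes everywhere.

Suppose next that $\gamma\geq1/2$. Let $z=rV$. Since $0\leq Q\leq Z$, we have $z^2+\gamma^2\leq\kappa^2$. With primes denoting $r\pt_r$, the equations read
$$
u'=-izu-\kappa v,\qquad v'=izv-\kappa u .
$$
Put $\varrho=|u|^2+|v|^2$ and $p+iw=2\bar uv$, so that $p^2+w^2\leq\varrho^2$. A computation gives
$$
\varrho'=-2\kappa p,\qquad\varrho''=4\kappa zw+4\kappa^2\varrho .
$$
By the Cauchy--Schwarz inequality, $|z||w|+\gamma|p|\leq|\kappa|\varrho$. Hence $\varrho''\geq2\gamma|\varrho'|$, and $\varrho'+2\gamma\varrho$ is non-decreasing. It tends to $0$ at infinity, so it is non-positive. This means that $r^{2\gamma}\varrho$ is non-increasing. But $2\gamma\geq1$ and $\int_0^\infty\varrho\,dr\leq Z$, which forces $\varrho\equiv0$.
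\end{proof}

\subsection*{Step 4 (Rigidity)}

\begin{prop}\label{prop:rigid}
The set $\cC$ is empty.
\end{prop}

\begin{proof}
Suppose not, and let $Z_*\geq\eps_0$ be the infimum of the charge over $\cC$. Take $\eps$ from Lemma~\ref{lem:static} with $Z_0=Z_*$. Choose an element of $\cC$ with $Z\leq Z_*+\eps$. Its function $\ell$ is finite and positive on $(-\infty,0]$.

We first claim that, for some $L$,
\begin{equation}\label{eq:tight}
Q(t,L\ell(t))\geq Z_*-\eps\qquad\text{for all }t\leq0 .
\end{equation}
Otherwise there are $t_n\leq0$ with $Q(t_n,n\ell(t_n))<Z_*-\eps$. We apply Lemma~\ref{lem:extract} to the rescalings at $(t_n,\ell(t_n))$. It gives an element of $\cC$ with charge at most $Z_*-\eps$, which contradicts the definition of $Z_*$.

Next, \eqref{eq:flat} says that $-\pt_r(Z-Q)\leq k^2(Z-Q)/r$. Integrating in $r$ and using monotonicity, we get for $0<\delta<1$
$$
Z-Q(t,\delta|t|)\leq(2/\delta)^{k^2}\big(Z-Q(t,2|t|)\big)\leq(2/\delta)^{k^2}\big(Z-Q(0,|t|)\big).
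$$
The right side tends to $0$ as $t\to-\infty$. Since $Z>\eps_0$, we conclude that $\ell(t)=o(|t|)$.

Given $n$, choose $\tau$ so large that $\ell\leq\tau/(4n)$ on $[-3\tau,-\tau]$. Start from $t^0=-2\tau$. If $\ell(t)>2\ell(t^j)$ for some $t$ with $|t-t^j|\leq n\ell(t^j)$, call this point $t^{j+1}$. By induction,
$$
|t^j-t^0|\leq2n\ell(t^{j-1})\leq\tau/2 .
$$
So all the intervals involved lie in $[-3\tau,-\tau]$, where $\ell$ is bounded, and the process stops. We obtain $t_n$ such that $t\leq0$ and $\ell(t)\leq2\ell(t_n)$ whenever $|t-t_n|\leq n\ell(t_n)$.

Rescale at $(t_n,\ell(t_n))$ and pass to a limit by Lemma~\ref{lem:compact}. By \eqref{eq:tight}, the limit satisfies $|Q-Z_*|\leq\eps$ on $\{r\geq2L\}$. By Lemma~\ref{lem:static} and scaling, it has $\psi\equiv0$, so $Q$ is constant. On the other hand, $Q(0,1)=\eps_0$, and $Q(0,r)\lesssim r^{3/4}$ by \eqref{eq:small}. This is a contradiction.
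\end{proof}

\subsection*{Step 5 (Conclusion)}
Let $\Psi$ be as in Theorem~\ref{thm:bound}. Using Proposition~\ref{prop:rigid}, we show in Appendix~\ref{app:global} that $\Psi$ is global. It therefore defines a solution on $\Pi$ with $Q(t,0^+)=0$ for all $t$.

Since $\psi(0)\in H^1(0,\infty)$ vanishes at infinity, \eqref{eq:flat} at $t=0$ shows that $h_-(y)\to0$ as $y\to+\infty$. By \eqref{eq:flat} again, $v\to0$ along every ray $P_\sigma^+$. In the same way, $u\to0$ along every ray $P^-_\sigma$. So Part $(i)$ follows from Lemma~\ref{lem:rad}.

If $Z\leq\eps_0$, Part $(ii)$ is \eqref{eq:small}. If $Z>\eps_0$, we claim that
\begin{equation}\label{eq:loud}
\int_{|y-t|\leq L\ell(t)}H(y)^2\,dy\geq\frac1L\qquad\text{for all }t\in\R,
\end{equation}
where $L$ depends only on $g$, $\pi$ and a bound for $Z$. Suppose that \eqref{eq:loud} fails for every $L=n$, for some solution and some time depending on $n$. After rescaling, these solutions satisfy the hypotheses of Lemma~\ref{lem:extract}. Then $\cC$ is not empty, contrary to Proposition~\ref{prop:rigid}.

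By \eqref{eq:loud}, we have $\cH(t,r)\gtrsim\min(1,r/\ell(t))^{3/4}$. For $r\leq\ell(t)$, Part $(ii)$ now follows from \eqref{eq:small}. For $r\geq\ell(t)$, it follows from $Q\leq Z$.

Finally, Part $(ii)$ and Young's inequality give $\|Q(\cdot,r)\|_{L^2(\R)}\lesssim r^{1/2}$. Since $|\nabla V|=|g|Q/r^2$ in $\R^3$, this proves Part $(iii)$. \hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:scat}}

We consider $t\to+\infty$. The other direction is the same, with the roles of $u$ and $v$ exchanged.

\subsection*{Step 1 (No Charge Remains inside the Light Cone)}
By \eqref{eq:flux}, the limit $G(A)=\lim_{t\to\infty}Q(t,t-A)$ exists, is attained from below, and is non-increasing in $A$. We show that $G(A)\to0$ as $A\to\infty$.

Let $A>0$, $t\geq2A$ and $0<r\leq t-A$. Put $P=(t,r)$ and $q(t,r)=G(A)-Q(t,r)\geq0$. By \eqref{eq:flux},
$$
2\int_0^\infty|v(P^+_\sigma)|^2\,d\sigma=G(t-r)-Q(P)\leq q(t,r).
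$$
Hence $|u^\flat(P)|^2\lesssim q/r$.

To estimate $v^\flat(P)$, we cut the ray $P^-_\sigma$ at $\sigma_1=(t-r-A)/2$ and $\sigma_2=\sigma_1+A$. At these points, time minus radius equals $A$ and $-A$, respectively. By \eqref{eq:flux}, the integral $2\int|u|^2d\sigma$ over the three pieces is bounded as follows:
\begin{itemize}
\item on $[0,\sigma_1]$ by $q(t,r)$;
\item on $[\sigma_1,\sigma_2]$ by $Z$;
\item on $[\sigma_2,\infty)$ by $Z-Q(0,A)$, because $(0,A)\preceq P^-_{\sigma_2}$.
\end{itemize}
For $\sigma\geq\sigma_1$, the radius $r+\sigma$ is at least $t/4$. Applying the Cauchy--Schwarz inequality on each piece, we get
$$
-\pt_rq=|\psi|^2\lesssim\frac qr+h_+(t-r)^2+h_-(t+r)^2+\frac A{t^2}+\frac{Z-Q(0,A)}t .
$$

Fix $\delta\in(0,1)$ and apply Gronwall's lemma on $[\delta t,t-A]$. Since $q(t,t-A)\to0$ as $t\to\infty$, this gives
$$
\limsup_{t\to\infty}\big(G(A)-Q(t,\delta t)\big)\leq C_\delta\Big(\int_A^\infty h_+^2+Z-Q(0,A)\Big),
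$$
with $C_\delta$ independent of $A$. By Theorem~\ref{thm:bound}$(ii)$ and dominated convergence,
$$
\limsup_{t\to\infty}Q(t,\delta t)\lesssim\delta^{3/4}.
$$
Letting first $A\to\infty$ and then $\delta\to0$, we obtain $G(A)\to0$. Since also $Q(t,t+A)\geq Q(0,A)$, we have proved that
\begin{equation}\label{eq:shell}
\lim_{A\to\infty}\ \limsup_{t\to\infty}\int_{|r-t|\geq A}\rho(t,r)\,dr=0 .
\end{equation}
By Newton's theorem, $tV(t,t)=g\int\rho(t,r)\min(1,t/r)\,dr$. This tends to $gZ$ by \eqref{eq:shell}, which proves Part $(iii)$.

\subsection*{Step 2 (The Radiation Field)}
For fixed $y$, let $w_a(t)=e^{i\Theta(t)}u_a(t,t-y)$. By \eqref{eq:uv},
$$
\frac{dw_a}{dt}=-i\big(V(t,t-y)-V(t,t)\big)w_a-\kappa_ae^{i\Theta(t)}\frac{v_a(t,t-y)}{t-y}.
$$
For large $t$, the difference of potentials is $O(|y|t^{-2})$, and $|w|\leq h_+(y)+O(t^{-1/2})$ by \eqref{eq:flat}. The last term is integrable in $t$ by the proof of Lemma~\ref{lem:rad}. Hence $w(t)$ has a limit $F(y)$, with $|F|=h_+$.

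By dominated convergence, the limit holds in $L^2(|y|\leq A)$ for each $A$. By \eqref{eq:flat}, $v(t)\to0$ in $L^2(|r-t|\leq A)$. Together with \eqref{eq:shell}, this yields
\begin{equation}\label{eq:profile}
\big\|e^{i\Theta(t)}\psi(t)-(F(t-\cdot),0)\big\|_{L^2(0,\infty)}\to0 .
\end{equation}
In particular $\int h_+^2=Z$, and Part $(i)$ is proved.

\subsection*{Step 3 (The Free Wave)}
It remains to find, in each partial wave subspace, a free solution with the asymptotics $(F_a(t-r),0)$.

Suppose first that $F_a=f'$ with $f\in C_c^\infty(\R)$. For large $t$, the pair
$$
\Big(f'(t-r),\ \frac{\kappa_a}{2r}f(t-r)\Big)
$$
is supported away from the origin. It solves \eqref{eq:uv} with $V=0$ up to an error whose $L^2$ norm is $O(t^{-2})$. By Duhamel's formula and unitarity (Cook's method), it differs from a free solution by $o(1)$ in $L^2$.

The resulting map from $F_a$ to the initial value of this free solution is a linear isometry. Functions of the form $f'$ are dense in $L^2(\R)$, so the map extends to all $F_a\in L^2(\R)$, with the same asymptotics. Now \eqref{eq:profile} gives Part $(ii)$. Uniqueness follows from unitarity. \hfill$\blacksquare$

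\appendix

\section{Weighted Estimates for the Coulomb Potential}\label{app:linear}

In this appendix we fix one component, with parameter $\kappa$. The first component of $\cT_V^2(u,v)$ is
\begin{equation}\label{eq:T2}
\kappa^2\int_0^\infty\!\!\int_0^\infty\omega\,\frac{u(t+\sigma-\sigma',\,r+\sigma+\sigma')}{(r+\sigma)(r+\sigma+\sigma')}\,d\sigma\,d\sigma',
\end{equation}
where $\omega$ is a continuous phase factor. The second component has the same form. This is an integral over the two-dimensional region $\{P'\succeq P\}$. It converges absolutely for functions that are $O(r^{-s})$ there, for any $s>0$. On such functions, $\cT_V^2$ therefore turns measurable functions into continuous ones. It also turns weak-$*$ convergence under a common bound into pointwise convergence.

\begin{lemma}[Gain of decay]\label{lem:gain}
Suppose that $r|V|+r^2|\nabla V|\lesssim1$. Let $\Sigma\subset\Pi$ be open and contain the outward rays from each of its points. If $\phi$ is continuous, $\phi=\cT_V\phi$, and $|\phi|\lesssim r^{-s}$ on $\Sigma$ for some $s>0$, then $|\nabla\phi|\lesssim r^{-s-1}$ on $\Sigma$.
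\end{lemma}

\begin{proof}
The pair $\phi=(u,v)$ solves \eqref{eq:uv}. Hence $(\pt_t+\pt_r)u$ and $(\pt_t-\pt_r)v$ are $O(r^{-s-1})$.

Apply $\pt_t-\pt_r$ to the integral representing $u$, at fixed $\sigma$. On $v(P^+_\sigma)$ it gives $O((r+\sigma)^{-s-1})$. On the phase it gives $O(\int_0^\infty(r+\sigma')^{-2}d\sigma')=O(1/r)$. On $(r+\sigma)^{-1}$ it gives $(r+\sigma)^{-2}$. So $(\pt_t-\pt_r)u=O(r^{-s-1})$. The argument for $(\pt_t+\pt_r)v$ is the same.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\zeta\in\R$, $\cT=\cT_{\zeta/r}$ and $\gamma=\mathrm{Re}\sqrt{\kappa^2-\zeta^2}$. The following estimates hold for every continuous $\phi$ for which the left side is finite. The constants depend only on $\kappa$, $\zeta$ and the exponents.
\begin{enumerate}
\item[(a)] If $W$ is a weight of type $(s_1,s_2)$ with $s_2<\gamma$, then $\|\phi\|_W\leq C\|\phi-\cT\phi\|_W$.
\item[(b)] If $s>\gamma$ and $r_0>0$, then $\displaystyle\sup_{r\geq r_0}r^s|\phi|\leq C\sup_{r\geq r_0}r^s|\phi-\cT\phi|$.
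\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. The operator $\cT$ commutes with time translations and dilations, and these preserve the class of weights. So there are $W_n$ and $\phi_n$ such that, with $f_n=\phi_n-\cT\phi_n$,
$$
\|\phi_n\|_{W_n}=1,\qquad W_n(0,1)=1,\qquad|\phi_n(0,1)|\geq\tfrac12,\qquad\|f_n\|_{W_n}\to0 .
$$
With $R=\max(r,1+|t|)$, we have $(0,1)\preceq(t,R)$. Therefore
$$
W_n(t,r)\leq\overline W(t,r):=r^{-s_2}R^{s_2-s_1}.
$$
Along a subsequence, $\phi_n\rightharpoonup\phi$ weak-$*$ in $L^\infty_{\rm loc}$. The limit satisfies $|\phi|\leq\overline W$ and $\phi=\cT\phi$. We take the continuous representative $\cT^2\phi$. Since $\phi_n=f_n+\cT f_n+\cT^2\phi_n$, formula \eqref{eq:T2} gives $|\phi(0,1)|\geq1/2$.

If (b) fails, the same argument gives a nonzero solution of $\phi=\cT\phi$ on $\{r\geq1\}$ with $|\phi|\leq r^{-s}$. In this case we put $s_1=s$ and work on $\{r>1\}$.

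We show that neither limit can exist. After convolution in time with a test function, we may assume that $\phi$ is smooth in $t$ and still nonzero, and that its time derivatives obey bounds of the same form. On each set
$$
\Sigma=\{r>r_1,\ |t|<r+b\},
$$
we have $|\phi|\lesssim r^{-s_1}$. Every $\pt_t^j\phi$ is a fixed point of $\cT$. By Lemma~\ref{lem:gain} and induction, $|\pt_t^j\phi|\lesssim r^{-s_1-j}$ on $\Sigma$.

In the norm $\sup_\Sigma r^p\max(|u|,|v|)$, the operator $\cT$ has norm at most $|\kappa|/p$. Taking $p=s_1+j$, we see that $\pt_t^j\phi=0$ for $j\geq|\kappa|$. The sets $\Sigma$ exhaust the domain, so $\phi$ is a polynomial in $t$.

Let $d$ be its degree. The $d$-th difference of $\phi$ in time, with step $1$, is a nonzero function $\chi(r)$ that solves
$$
r\pt_r\chi=\begin{pmatrix}-i\zeta&-\kappa\\-\kappa&i\zeta\end{pmatrix}\chi .
$$
It tends to $0$ at infinity. The eigenvalues of the matrix are $\pm\sqrt{\kappa^2-\zeta^2}$, so $\gamma>0$ and $|\chi|=cr^{-\gamma}$ with $c>0$. In case (a), this contradicts $\chi=O(r^{-s_2})$ as $r\to0$. In case (b), it contradicts $\chi=O(r^{-s})$ as $r\to\infty$.
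\end{proof}

\section{Compactness in the Absence of Radiation}\label{app:compact}

\begin{lemma}\label{lem:compact}
Let $0<\tau\leq\infty$ and $\Omega=(-\infty,\tau)\times(0,\infty)$. Let $(\psi_n,Q_n)$ be solutions with bounded charges, defined on time intervals that eventually contain each compact subset of $(-\infty,\tau)$. Suppose that
$$
|\psi_n|\leq Cr^{-1/2}+e_n,\qquad e_n\to0\ \text{ in }L^2_{\rm loc}(\Omega).
$$
If $\tau<\infty$, suppose also that $\psi_n\to0$ in $L^2_{\rm loc}(\Omega\cap\{r>\tau-t\})$. Then there is a non-radiating solution $(\psi,Q)$ on $\Pi$ such that, along a subsequence, $Q_n\to Q$ locally uniformly on $\Omega$.
\end{lemma}

\begin{proof}
Along a subsequence, $\psi_n\rightharpoonup\psi$ in $L^2_{\rm loc}$, with $|\psi|\leq Cr^{-1/2}$. By \eqref{eq:Q}, the $Q_n$ are bounded in $W^{1,1}_{\rm loc}$. So we may assume that they converge almost everywhere to a function $Q$ with $|\nabla Q|\lesssim1/r$. The $Q_n$ are monotone for $\preceq$ and $Q$ is continuous, so the convergence is locally uniform. Then $V_n\to V$ locally uniformly, and \eqref{eq:uv} passes to the limit.

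The sequences $(\pt_t+\pt_r)u_n$ and $(\pt_t-\pt_r)v_n$ are bounded in $L^2_{\rm loc}$. By the div--curl lemma \cite{Ta}, this implies $\overline{u_{n,a}}\,v_{n,a}\to\overline{u_a}\,v_a$ in distributions. Both $\psi_n$ and $\psi$ satisfy
$$
(\pt_t+\pt_r)|u|^2=-\frac2r\sum_a\kappa_a\,\mathrm{Re}(\overline{u_a}v_a).
$$
Let $\mu$ be a weak limit of $|u_n|^2-|u|^2$. Then $(\pt_t+\pt_r)\mu=0$ and $0\leq\mu\leq C^2/r$. Every ray $P^+_\sigma$ either reaches $r=\infty$ within $\Omega$ or enters $\{r>\tau-t\}$, where $\mu=0$. Hence $\mu\equiv0$.

The same argument applies to $v_n$ along the rays $P_\sigma^-$. So $\psi_n\to\psi$ strongly in $L^2_{\rm loc}$, and \eqref{eq:Q} holds in the limit.

If $\tau<\infty$, then $\psi=0$ and $Q$ is constant on $\{r>\tau-t\}$. We extend them by these values to $t\geq\tau$. Integrating along rays gives $\psi=\cT_V\psi$ almost everywhere. By \eqref{eq:T2}, $\psi$ has a continuous representative.
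\end{proof}

\section{Global Existence}\label{app:global}

Let $\Psi$ be a nonzero spherically symmetric $H^1$ solution on $[0,T)$, and suppose that $T<\infty$ is its maximal time. Negative times are treated in the same way. In this appendix, constants may depend on $\Psi$. Integrating along $P_\sigma^-$ back to time $0$, as in Lemma~\ref{lem:rad}, gives
\begin{equation}\label{eq:vin}
|v(t,r)|\leq\|v(0)\|_{L^\infty}+k(Z/r)^{1/2}\lesssim r^{-1/2}\qquad\text{for }r\leq2 .
\end{equation}

\begin{lemma}\label{lem:huygens}
Let $R\leq1$ and $3R\leq t_0<T$. Suppose that $Q(t,r)\leq(r/R)^{3/4}$ for all $t\in[t_0-3R,t_0]$ and $r>0$. Then $Q(t_0,r)\leq C_0r/R$ for all $r>0$, with $C_0$ independent of $R$ and $t_0$.
\end{lemma}

\begin{proof}
Rescale at $(t_0,R)$. We may assume $r<1/4$. By \eqref{eq:Q}, $|V|\lesssim|x|^{-1/4}$ for $t\in[-3,0]$.

Let $\chi$ be a cutoff equal to $1$ on $\{|x|\leq1\}$ and supported in $\{|x|\leq2\}$. As in \cite{LL}, we treat the commutator with $\chi$ as a source. The function $\chi\Psi$ solves the free Dirac equation with source $F=\chi V\Psi+i(\alpha\cdot\nabla\chi)\Psi$. This source is supported in $\{|x|\leq2\}$ and satisfies $|F|\lesssim|x|^{-1/4}|\Psi|$.

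The kernel of $e^{-s\alpha\cdot\nabla}$ is supported on the sphere $|x|=|s|$, by the strong Huygens principle. In Duhamel's formula from time $-3$, the initial value therefore does not contribute on $\{|x|\leq r\}$. By unitarity,
$$
Q(0,r)^{1/2}\leq\int_0^3\|F(-s)\|_{L^2(||x|-s|\leq r)}\,ds .
$$
A dyadic decomposition gives $\|F(-s)\|^2_{L^2(|x|\leq3r)}\lesssim r^{1/4}$. So the range $s\leq2r$ contributes $O(r)$.

For $|y|\leq r$, consider the ray $s\mapsto(-s,s+y)$ up to radius $2$. By \eqref{eq:flux} and the hypothesis, $\int|u|^2\lesssim\mu^{3/4}$ over the part where the radius is comparable to $\mu$. Integrating \eqref{eq:uv} inward from radius $2$ and using \eqref{eq:vin}, we deduce that $|v|\lesssim\mu^{-1/8}$ on that part. Hence $\int\rho\lesssim\mu^{3/4}$ there.

By the Cauchy--Schwarz inequality, the range $\mu\leq s\leq2\mu$, where $2r\leq\mu\leq3$, contributes at most a constant times
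$$
\mu^{-1/4}\,\mu^{1/2}\,(r\mu^{3/4})^{1/2}=r^{1/2}\mu^{5/8}.
$$
The sum over dyadic $\mu$ is $O(r^{1/2})$.
\end{proof}

Define $\Lambda(t)$ by $\Lambda(t)^{-3/4}=\sup_{r>0}r^{-3/4}Q(t,r)$. Hardy's inequality gives $Q(t,r)\lesssim r^2\|\nabla\Psi(t)\|_{L^2}^2$, and $Q\leq Z$. So $\Lambda$ is bounded below on compact subintervals of $[0,T)$.

If $\Lambda$ is bounded below on all of $[0,T)$, Lemma~\ref{lem:huygens} gives $Q\lesssim r$ for $t\geq T/2$. Then $|\nabla V|\lesssim1/|x|$, and Hardy's inequality yields
$$
\frac d{dt}\|\nabla\Psi\|_{L^2}\leq\|(\nabla V)\Psi\|_{L^2}\lesssim\|\nabla\Psi\|_{L^2}.
$$
This contradicts the maximality of $T$.

There are therefore $t_n\to T$ such that $\lambda_n=\Lambda(t_n)\to0$ and $\Lambda\geq\lambda_n/2$ on $[0,t_n]$. Let $(\psi_n,Q_n)$ be the rescalings at $(t_n,\lambda_n)$. They satisfy $Q_n(t,r)\leq(2r)^{3/4}$ for $t\leq0$. By Lemma~\ref{lem:huygens}, they also satisfy $Q_n(0,r)\leq\min(2C_0r,Z)$.

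The maximum of $r^{-3/4}Q_n(0,r)$ equals $1$. It must then be attained at a point of $[(2C_0)^{-4},Z^{4/3}]$. Hence
\begin{equation}\label{eq:bubble}
Q_n(0,Z^{4/3})\geq c_0:=(2C_0)^{-3}.
\end{equation}

By monotonicity, $Q(t,T-t)$ decreases to a limit $Z_c$ as $t\to T$. Also $Q(t,r)\leq Q(t_1,r+t-t_1)$ for $t_1\leq t<T$. It follows that
\begin{equation}\label{eq:cone}
\limsup_{t\to T,\ r\to0}Q(t,r)\leq Z_c .
\end{equation}
With $\tau_n=(T-t_n)/\lambda_n$, we deduce $c_0\leq Z_c\leq Q_n(0,\tau_n)\leq\tau_n^{3/4}$. So we may assume that $\tau_n\to\tau\in(0,\infty]$.

By \eqref{eq:cone}, the charge in $\{T-t<r<\delta\}$ tends to $0$ as $t\to T$ and $\delta\to0$. For $r<T-t$, we integrate along $P^+_\sigma$ up to the cone $\{r=T-t\}$. This gives
$$
|u(t,r)|\leq e(t,r)+k(Z/r)^{1/2},\qquad e(t,r)=|u(T-s,s)|,\quad s=\tfrac12(T-t+r).
$$
By \eqref{eq:flux},
$$
\int_0^{T-t}e(t,r)^2\,dr\leq Q(t,T-t)-Z_c\to0\quad\text{as }t\to T .
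$$
Together with \eqref{eq:vin}, these facts show that $(\psi_n,Q_n)$ satisfies the hypotheses of Lemma~\ref{lem:compact}. The limit is non-radiating, has $Q(t,r)\leq(2r)^{3/4}$ for $t\leq0$, and has charge at least $c_0$ by \eqref{eq:bubble}. It belongs to $\cC$, which contradicts Proposition~\ref{prop:rigid}. Hence $T=\infty$. \hfill$\blacksquare$

\end{document}
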